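\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ext}{\mathsf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\newcommand{\en}[1]{\|#1\|_{\mathrm{en}}}
\DeclareMathOperator{\tr}{trace}
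\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}

\title{Derivation of generalized hydrodynamics with a force term from von Neumann's equation for a trapped Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider $N$ bosons on the line with a contact repulsion of arbitrary fixed strength. Integrability is broken by a slowly varying external potential and by a long range pair potential. We prove that on the Euler scale the local distribution of rapidities converges, for all times, to the solution of the equation of generalized hydrodynamics with a force term, as predicted for external fields in [B. Doyon and T. Yoshimura, SciPost Phys. \textbf{2}, 014 (2017)]. Neither ergodicity nor local equilibrium is assumed, and the result covers quenches from the ground state of a trap. The proof carries the quantum modulated energy method of Golse--Paul and Ben Porat over to the plane of scattering coordinates.
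\end{abstract}

\section{Introduction}

\textbf{General background.} A gas of $N$ bosons on the line with contact repulsion $c>0$ is described by the Lieb--Liniger Hamiltonian \cite{LL}
\[
H_N:=-\frac12\sum_{j=1}^N\partial_{x_j}^2+c\sum_{i<j}\delta(x_i-x_j).
\]
The Bethe ansatz diagonalizes $H_N$ in terms of $N$ conserved real numbers, the \emph{rapidities}. In the laboratory the gas is held in a trap, where the Bethe ansatz does not apply and the rapidities are not conserved. We put $\ep:=1/N$ and study the von Neumann equation
\begin{equation}\label{vN}
i\ep\,\partial_tR_N(t)=[\mathscr H_N(t),R_N(t)],\qquad R_N(0)=R_N^{in},
\end{equation}
where
\[
\mathscr H_N(t):=H_N+\mathscr V_N(t),\qquad
\mathscr V_N(t):=\sum_jV(t,\ep x_j)+\ep\sum_{i<j}w(\ep x_i-\ep x_j).
\]
The density and the coupling are of order $1$, while lengths and times are of order $N$. This is the Euler scaling. In the variables $\ep x_j$ it is also the combined mean field and semi-classical scaling, with $\hbar=1/N$ and pair potential $w+c\delta$. The contact part, however, is too strong to act through a mean field.

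The expected limit is the equation of \emph{generalized hydrodynamics} for the density $\rho(t,x,k)$ of particles at position $x$ with rapidity $k$:
\begin{equation}\label{GHD}
\partial_t\rho+\partial_x(v_\rho\rho)+F_\rho\,\partial_k\rho=0,\qquad
F_\rho:=-\partial_xV-\int w'(x-x')\rho(dx'dk').
\end{equation}
The effective velocity $v_\rho$ is determined at each $(t,x)$ by
\begin{equation}\label{veff}
v_\rho\,(1+\varphi*\rho)=k+\varphi*(v_\rho\rho),\qquad \varphi(k):=\frac{2c}{c^2+k^2},
\end{equation}
where $*$ is convolution in $k$. The equation was proposed without force in \cite{CDY,BCDF}, and the force term was introduced in \cite{DY}. The equation with force is the one tested in experiments on trapped atoms \cite{SBDD,Mal}. The usual argument for it postulates that every fluid cell stays in a generalized Gibbs state.

Generalized hydrodynamics has been proved for several classical systems: hard rods \cite{BDS}, the box-ball system \cite{CS} and the Toda lattice \cite{AN}. For the quantum Calogero model an exact linear transport equation was found in \cite{BE} and extended to a harmonic trap in \cite{Sar}. For the Bose gas, the free fermion case $c=\infty$ is treated in \cite{Gr}, and \cite{BEG} works perturbatively around it. For $0<c<\infty$ and $V=w=0$, Doyon and H\"ubner \cite{DH} propose four routes to a derivation and point out the steps missing in each. The derivation of Euler's equations from quantum dynamics in \cite{NY} assumes an ergodicity hypothesis. The Cauchy problem for \eqref{GHD} without force is solved in \cite{HD}, where the case of a trap is left open. We know of no derivation of \eqref{GHD} with a force for any $0<c<\infty$.

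\medskip
\textbf{Main contribution of the current work.} Theorem \ref{main} derives \eqref{GHD} from the non-integrable dynamics \eqref{vN}, for every $c>0$ and on arbitrary time intervals. The initial state may be pure or mixed, and the limiting profile need not be continuous. Corollary \ref{quench} verifies the hypotheses for the ground state of a trap. We also obtain global existence and uniqueness for \eqref{GHD}.

The strategy comes from Ben Porat's derivation of the 2D Euler equation \cite{BP}, which builds on Golse and Paul \cite{GP}, Serfaty \cite{Se} and Brenier \cite{Br}. One quantizes a planar Coulomb modulated energy and recognizes it, and its time derivative, as averages of classical quantities. A classical commutator inequality, applied under the average, then closes a Gronwall estimate. Three points are different here.

First, the plane is a phase plane. Its coordinates are the rapidity $k$ and the position $y$ corrected by the scattering shifts. These coordinates come from \cite{DSY}, and their quantum version appears in \cite{DH}.

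Second, local rapidities do not commute, so there is no $N$-body density to average against. We obtain a substitute by cutting the line into boxes and measuring the rapidities in each box. The link with the coordinate $y$ rests on $L^2$ bounds, uniform in $N$, for the continuation of the wave function outside the sector $x_1<\dots<x_N$.

Third, we have no usable formula for $\mathscr V_N$ in the Bethe basis. We show instead that the continuation preserves vanishing on symmetric convex sets. This bounds repeated commutators with convex potentials, and $\mathscr V_N$ is a difference of two such potentials.

Section \ref{s:pre} introduces the modulated energy and states the results. Section \ref{s:gron} contains the Gronwall estimate, and section \ref{s:weak} converts it into weak convergence. Initial data are constructed in section \ref{s:typ}. The operator estimates are proved in section \ref{s:bethe}, and equation \eqref{GHD} is solved in appendix A.

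\section{Preliminaries and Main Result}\label{s:pre}

Let $\mathcal W$ be the Banach space of real $V\in C_b^2(\R)$ with $V''\in L^1$. We fix $c,T>0$, a potential $V\in C^1([0,T];\mathcal W)$ and an even $w\in\mathcal W$. Constants $C$ never depend on $N$.

We identify symmetric $L^2$ functions of $n$ variables with $L^2(\W_n)$, where $\W_n:=\{x_1<\dots<x_n\}$. The operator $H_n$ is defined by its quadratic form on $H^1$. Since $\mathscr V_N$ is bounded and $C^1$ in time, \eqref{vN} is solved by a unitary propagator which preserves the form domain. We write $p=-i\nabla$, and $L^2_a$ for antisymmetric functions. The only fact about integrability that we import is the orthogonality and completeness of the Bethe eigenfunctions on the line.

\begin{thm}[\cite{Ga}, chapter 4; see also \cite{Gu,HO}]\label{plancherel}
Let $\Theta(k):=\sum_{j<l}\arctan\frac{k_l-k_j}{c}$. The map
\[
\cU_n\Psi:=\sqrt{n!}\,\big(e^{i\Theta(p)}\Psi\big)\big|_{\W_n}
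\]
is unitary from $L^2_a(\R^n)$ onto $L^2(\W_n)$, and $\cU_n^*H_n\cU_n=\frac12|p|^2$.
\end{thm}

Thus the rapidities of $\psi$ are the momenta of $\cU_n^*\psi$. Local rapidities are measured by isolating a slice of the gas \cite{Dub}, and we define them in the same way. Fix $\ell=\ell_N$ with $\ell\to\infty$ and $\ep\ell\to0$.

\begin{defn}\label{measure}
For $\omega\in[0,\ell)$ and $b\in\mathbb Z$ let $I_b:=\omega+[b\ell,(b+1)\ell)$. A sequence $\beta=(b_1\le\dots\le b_N)$ splits the labels into consecutive blocks, of sizes $n_b:=\#\{j:b_j=b\}$. Put
\[
\Omega_\beta:=\W_N\cap\prod_jI_{b_j},\quad \W_\beta:=\prod_b\W_{n_b},\quad \cU_\beta:=\bigotimes_b\cU_{n_b},\quad X_j:=\ep(\omega+b_j\ell).
\]
For $\psi\in L^2(\W_N)$ regard $\psi_\beta:=\one_{\Omega_\beta}\psi$ as an element of $L^2(\W_\beta)$. Let $(\cJ\psi)(\omega,\beta,k)$ be the unitary Fourier transform of $\cU_\beta^*\psi_\beta$. Then $\cJ$ is an isometry into $L^2$ of the product of $d\omega/\ell$, counting measure and $dk$. A density operator $R=\sum_i\lambda_i|\psi_i\rangle\langle\psi_i|$ therefore defines a probability density $\sum_i\lambda_i|\cJ\psi_i|^2$, with expectation $\EE$. The \emph{empirical measure} of $R$ is the random probability measure on $\R^2$
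\[
\mu_N:=\ep\sum_{j=1}^N\delta_{(X_j,k_j)}.
\]
\end{defn}

We denote by $\rho_{N:1}$ the one-particle probability density of $R$ in the variable $\ep x$. It differs from the $x$-marginal of $\EE\mu_N$ by displacements of size at most $\ep\ell$.

Next we describe the scattering coordinates. For a probability measure $\mu$ on $\R^2$ put, with $\sgn0=0$,
\begin{align*}
Y_\mu(x,k)&:=x+\frac12\int\sgn(x-x')\,\varphi(k-k')\,\mu(dx'dk'),\\
u_\mu(x,k)&:=\frac12\int\sgn(x-x')\,\varphi'(k-k')\,\big(F_\mu(x)-F_\mu(x')\big)\,\mu(dx'dk'),
\end{align*}
and let $\cD\mu$ be the image of $\mu$ under $(x,k)\mapsto(Y_\mu(x,k),k)$. We have $|Y_\mu-x|\le1/c$ and $|\partial_kY_\mu|\le C$. The functions $F_\mu,u_\mu$ are bounded and Lipschitz, uniformly in $\mu$ and $t$. If $\mu_n\to\mu$ weakly and the $x$-marginal of $\mu$ has no atoms, then $Y_{\mu_n},F_{\mu_n},u_{\mu_n}$ converge locally uniformly, and so $\cD\mu_n\to\cD\mu$.

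If $\mu$ is a density, then $\partial_xY_\mu=1+\varphi*\mu$ and $\cD\mu(Y_\mu,k)=\mu/\partial_xY_\mu$. The inverse $X_\mu(\cdot,k)$ of $Y_\mu(\cdot,k)$ satisfies
\begin{equation}\label{Xlip}
0\le\partial_yX_\mu\le1,\qquad|\partial_kX_\mu|\le C\,\partial_yX_\mu .
\end{equation}
The second bound holds because $X_\mu(y,k+s)$ lies between the two values $X_\mu(y\pm C|s|,k)$. Hence the vector field $\bb_\mu$ defined by
\[
\bb_\mu(Y_\mu(x,k),k):=\big(k+u_\mu(x,k),\,F_\mu(x)\big)
\]
is Lipschitz and $\bb_\mu-(k,0)$ is bounded, uniformly in $\mu$ and $t$.

Let $\cA$ be the set of probability densities obeying the Pauli constraint $2\pi\mu\le1+\varphi*\mu$, that is $\cD\mu\le\frac1{2\pi}$. We call $\rho\in\cA$ \emph{admissible} if $\rho\le C_0e^{-\alpha(|x|+|k|)}$ for some $C_0,\alpha>0$. A \emph{solution} of \eqref{GHD} is a weakly continuous curve of admissible densities, with $C_0,\alpha$ uniform on $[0,T]$, which satisfies \eqref{GHD} in distributions. The following is proved in appendix A.

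\begin{prop}\label{target}
For each admissible $\rho^{in}$ there is a unique solution $\rho$ of \eqref{GHD} with $\rho(0)=\rho^{in}$. For any solution, $f:=\cD\rho$ satisfies
\begin{equation}\label{transport}
\partial_tf+\operatorname{div}(\bb_\rho f)=0,\qquad\operatorname{div}\bb_\rho=0 .
\end{equation}
\end{prop}

We now quantize $\cD\mu$. Let $\mathcal S_0$ be the space of real functions $G(y,k)=\int\check G(\xi,a)e^{i(\xi y+ak)}d\xi\,da$ with $\check G\in C_c^\infty$. For $G\in\mathcal S_0$ put
\[
\Op(G):=\int\check G(\xi,a)\,e^{i(\ep\xi x+ap)}d\xi\,da,\qquad
A[G]:=\cU_N\Big(\ep\sum_{j=1}^N\Op(G)_j\Big)\cU_N^* .
\]
The operator $A[G]$ is self-adjoint, with norm at most $\|\check G\|_1$. By the Gram--Schmidt process, choose an orthonormal basis $(G_m)\subset\mathcal S_0$ of $H^1(\R^2)$ whose span is dense in the Schwartz class. Given a solution $\rho$, with $f=\cD\rho$, the \emph{modulated energy} is
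\begin{equation}\label{modul}
\cE_{N,M}(t):=\sum_{m\le M}\tr\Big(\big(A[G_m]-\langle f(t),G_m\rangle\big)^2R_N(t)\Big),\qquad
\cE(t):=\sup_M\limsup_{N\to\infty}\cE_{N,M}(t).
\end{equation}
The kernel $\sum_mG_m(z)G_m(z')$ is the screened 2D Coulomb potential, that is, the Green function of $1-\Delta$. So \eqref{modul} is the analogue of the interaction part of the modulated energy in \cite{BP}. The truncation at $M$ replaces the removal of the diagonal.

\medskip
\textbf{Assumption (A).} $\ \sup_N\ep\,\tr(H_N^{1/2}R_NH_N^{1/2})<\infty$.
\medskip

We abbreviate this trace to $\tr(H_NR_N)$. Two classical inequalities will be needed. The first is the stress tensor estimate which underlies Serfaty's inequality \cite{Se}, in its elementary form for densities.

\begin{lem}\label{stress}
Let $\bb$ be a Lipschitz vector field, let $q,\bb q\in L^2(\R^2)$ and let $h=(1-\Delta)^{-1}q$. Then
\[
\Big|\int q\,\bb\cdot\nabla h\Big|\le C\|\nabla\bb\|_\infty\|q\|_{H^{-1}}^2 .
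\]
\end{lem}
\begin{proof}
We have $q\nabla h=\operatorname{div}\big(\frac12(h^2+|\nabla h|^2)I-\nabla h\otimes\nabla h\big)$. Test against $\chi(\cdot/r)\bb$, where $\chi$ is a cutoff function, and let $r\to\infty$.
\end{proof}

The second is proved in section \ref{s:weak}. Note that $\|\cD\mu-\cD\rho\|_2^2\le1/\pi$ for $\mu,\rho\in\cA$.

\begin{prop}\label{coercive}
Let $\rho$ be admissible, $\mu\in\cA$ and $d:=\|\cD\mu-\cD\rho\|_{H^{-1}}$. Then
\[
\sup_{\|\Lambda\|_{W^{1,\infty}}\le1}|\langle\mu-\rho,\Lambda\rangle|+\|(\bb_\mu-\bb_\rho)\,\cD\rho\|_2\le C\,d\log(e/d),
\]
where $C$ depends only on $c,V,w$ and on the constants $C_0,\alpha$ of $\rho$.
\end{prop}

The next two lemmas, proved in section \ref{s:bethe}, allow us to use these inequalities in the quantum problem. Put $\en{\psi}^2:=\|\psi\|^2+\ep\langle\psi,H_N\psi\rangle$. For uniformly bounded sequences of operators $S$ and of functions $\sigma(\omega,\beta,k)$, write
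\[
S\sim\sigma\quad\text{if}\quad\sup_{\en{\psi}\le1}\|\cJ S\psi-\sigma\cJ\psi\|\longrightarrow0\quad(N\to\infty).
\]
If $S\sim\sigma$ and $S'\sim\sigma'$, then for states satisfying (A)
\begin{equation}\label{pairing}
\tr(S^*S'R_N)=\EE[\bar\sigma\sigma']+o(1).
\end{equation}
If moreover $S'$ is uniformly bounded for $\en{\cdot}$, then $SS'\sim\sigma\sigma'$.

\begin{lem}[Averaging]\label{averaging}
Let $G\in\mathcal S_0$.

1. $A[G]\sim\langle\cD\mu_N,G\rangle$.

2. The operators $\dot A[G]:=\frac i\ep[\mathscr H_N(t),A[G]]$ are bounded uniformly in $N$ and $t$. If $\ell=N^{1/4}$, then
\[
\dot A[G]\sim\int\big(k+u_{\mu_N},F_{\mu_N}\big)\cdot\nabla G(Y_{\mu_N},k)\,d\mu_N .
\]
\end{lem}

\begin{lem}\label{compact}
Suppose that $R_N$ satisfies (A) and that the densities $\rho_{N:1}$ are tight. Then the laws of $\mu_N$ are tight. If they converge along a subsequence to $\Pi$, then $\Pi(\cA)=1$, and along that subsequence
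\[
\int\langle\mu,k^2/2\rangle\,\Pi(d\mu)\le\liminf\ep\,\tr(H_NR_N).
\]
\end{lem}

We can now state the main result.

\begin{thm}\label{main}
Let $\rho$ be a solution of \eqref{GHD} on $[0,T]$. Let $R_N(t)$ solve \eqref{vN}, with density operators $R_N^{in}$ satisfying (A). If $\cE(0)=0$, then $\cE(t)=0$ for all $t\in[0,T]$.

For any choice of $\ell$, the condition $\cE(t)=0$ is equivalent to $\mu_N(t)\to\rho(t)$ weakly in probability. Hence, if this convergence holds at time $0$, it holds for all $t\in[0,T]$, and $\rho_{N:1}(t)\to\int\rho(t,\cdot,k)\,dk$ weakly.
\end{thm}

\begin{cor}\label{quench}
Let $U$ be continuous with $U(x)\to\infty$ as $|x|\to\infty$, and let $R_N^{in}$ be the ground state of $H_N+\sum_jU(\ep x_j)$. Then $\mu_N(t)\to\rho(t)$ weakly in probability for all $t\in[0,T]$. Here $\rho$ solves \eqref{GHD} with the initial datum $\rho_U$ defined in \eqref{rhoU}.
\end{cor}

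\begin{rem}
By \eqref{transport}, $f$ is transported by an area preserving flow. Thus the trapped gas does not thermalize on the Euler scale. In corollary \ref{quench}, $2\pi f(t)$ is an indicator function at all times. It was observed in \cite{DDKY} that such solutions agree with the compressible Euler equations as long as there is a single Fermi sea at each point. The corollary remains valid after this description breaks down.
\end{rem}

\begin{rem}
We obtain no rate of convergence. Since $V$ is bounded, a harmonic potential must be flattened outside some bounded interval; no such restriction applies to $U$. Every admissible profile is attained by some states (section \ref{s:typ}), but we do not identify the profile of a trapped Gibbs state.
\end{rem}

\section{Gronwall Estimate}\label{s:gron}

\emph{Proof of the first assertion of theorem \ref{main}.} The quantity $\cE$ does not depend on $\ell$, so we take $\ell=N^{1/4}$.

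\textbf{Step 1. A priori bounds.} Both $\mathscr V_N$ and $\partial_t\mathscr V_N$ have norm at most $CN$. By the energy identity, $R_N(t)$ satisfies (A) uniformly in $t$. The densities $\rho_{N:1}(0)$ are tight by proposition \ref{equiv} below, whose proof does not use this section. For smooth bounded $\chi$, the continuity equation gives
\[
\Big|\frac d{dt}\int\chi\,\rho_{N:1}(t)\Big|\le\|\chi'\|_\infty\big(2\ep\tr(H_NR_N(t))\big)^{1/2}\le C\|\chi'\|_\infty .
\]
Hence the densities $\rho_{N:1}(t)$ are tight, and lemma \ref{compact} applies at each time.

\textbf{Step 2. Calculation of $\dot\cE_{N,M}$.} By \eqref{vN} and \eqref{transport},
\[
\dot\cE_{N,M}=2\sum_{m\le M}\operatorname{Re}\tr\Big(\big(A[G_m]-\langle f,G_m\rangle\big)\big(\dot A[G_m]-\langle\bb_\rho f,\nabla G_m\rangle\big)R_N\Big).
\]
For fixed $M$ this is bounded uniformly in $N$ and $t$. Let $I_M(t)$ be its upper limit as $N\to\infty$. Fix $t$, and choose a subsequence which realizes $I_M(t)$ and along which the law of $\mu_N(t)$ converges to some $\Pi_M$.

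The two functionals of $\mu_N$ in lemma \ref{averaging} are bounded, and continuous at every point of $\cA$. For $\mu\in\cA$ write $g:=\cD\mu$ and $h:=(1-\Delta)^{-1}(g-f)$, so that $\langle g-f,G_m\rangle=(h,G_m)_{H^1}$. Let $P_M$ be the orthogonal projection of $H^1$ onto the span of $G_1,\dots,G_M$. Then \eqref{pairing} gives
\begin{equation}\label{IM}
I_M(t)=2\int\big\langle\bb_\mu g-\bb_\rho f,\nabla P_Mh\big\rangle\,\Pi_M(d\mu).
\end{equation}
Applying \eqref{pairing} to each $\cE_{N,M'}$ in the same way, and using monotone convergence, we get
\begin{equation}\label{dE}
\int\|g-f\|_{H^{-1}}^2\,\Pi_M(d\mu)\le\cE(t)\le1 .
\end{equation}

\textbf{Step 3. Removing the truncation.} Since $g\le\frac1{2\pi}$, we have $\|\bb_\mu g\|_2^2\le C\langle\mu,1+k^2\rangle$. By lemma \ref{compact}, $\int\|\bb_\mu g-\bb_\rho f\|_2^2\,d\Pi_M\le C$. Hence $|I_M(t)|\le C$ uniformly in $M$ and $t$.

The family $(\Pi_M)_M$ is tight. When $\mu\in\cA$ ranges over a tight set, the densities $g$ are tight and uniformly bounded, so $h$ ranges over a relatively compact subset of $H^1$. Therefore $\int\|h-P_Mh\|_{H^1}^2\,d\Pi_M\to0$. We may thus replace $P_Mh$ by $h$ in \eqref{IM}, with an error which vanishes as $M\to\infty$.

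\textbf{Step 4. Applying the commutator inequality.} Write
\[
\bb_\mu g-\bb_\rho f=\bb_\mu(g-f)+(\bb_\mu-\bb_\rho)f .
\]
Apply lemma \ref{stress} to the first term and proposition \ref{coercive} to the second. With $d=\|g-f\|_{H^{-1}}$ and $\varpi(s):=s\log(e/s)$, we get
\[
\big|\big\langle\bb_\mu g-\bb_\rho f,\nabla h\big\rangle\big|\le Cd^2+Cd^2\log(e/d)\le C\varpi(d^2).
\]
The function $\varpi$ is concave and increasing on $[0,1]$. Jensen's inequality and \eqref{dE} give $\limsup_MI_M(t)\le C\varpi(\cE(t))$.

\textbf{Step 5. Conclusion.} Integrate $\dot\cE_{N,M}$ in time and apply Fatou's lemma, first in $N$ and then in $M$. Since $\cE_{N,M}$ increases with $M$,
\[
\cE(t)\le\cE(0)+C\int_0^t\varpi(\cE(s))\,ds .
\]
As $\cE(0)=0$ and $\int_0^1ds/\varpi(s)=\infty$, Osgood's form of Gronwall's lemma gives $\cE\equiv0$. \qed

\section{Weak Convergence}\label{s:weak}

Put $f=\cD\rho$ and $g=\cD\mu$, with $\rho$ admissible and $\mu\in\cA$. Since $Y_\mu$ is increasing in $x$,
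\begin{equation}\label{fixed}
Y_\mu(x,k)=x+\frac12\int\varphi(k-k')\sgn\big(Y_\mu(x,k')-y'\big)\,g(y',k')\,dy'dk' .
\end{equation}
This is the fixed point equation of H\"ubner and Doyon \cite{HD}, and we use their contraction constant. Namely, $f(y,k)\le f^*(k):=\min(\frac1{2\pi},C_0e^{-\alpha|k|})$, and
\begin{equation}\label{theta}
\theta:=\|\varphi*f^*\|_\infty<1 .
\end{equation}
Indeed $\varphi*f^*$ is continuous, vanishes at infinity, and is everywhere smaller than $\frac1{2\pi}\int\varphi=1$.

\medskip
\emph{Proof of proposition \ref{coercive}.} The argument works with any number $d\in(0,1]$ such that $d\ge\|g-f\|_{H^{-1}}$, so we may assume $d>0$. Choose $r=C\log(e/d)\ge1$ so that $f$ has mass at most $d$ outside the disc $B_r$.

\textbf{Step 1. Test functions without decay.} Let $0\le\chi\le1$ equal $1$ on $B_r$ and $0$ outside $B_{2r}$, with $|\nabla\chi|\le2/r$. Both densities have mass one, so
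\[
\int(1-\chi)(f+g)=2\int(1-\chi)f+\int\chi\,(f-g)\le Crd .
\]
Splitting a bounded Lipschitz function as $G=\chi G+(1-\chi)G$, we obtain
\begin{equation}\label{test}
|\langle g-f,G\rangle|\le Cd\,\big(\|\nabla G\|_{L^2(B_{2r})}+r\|G\|_\infty\big).
\end{equation}

\textbf{Step 2. The coordinate change.} Let $D:=Y_\mu-Y_\rho$. Subtracting the two equations \eqref{fixed} gives $|D|\le|Z|+\varphi*(f^*|D|)$, where
\[
Z(x,k):=\frac12\int\varphi(k-k')\sgn\big(x-X_\mu(y',k')\big)\,(g-f)(y',k')\,dy'dk' .
\]
Fix $k$, and let $\zeta\in C_c^\infty(\R)$ satisfy $\int\zeta^2e^{\alpha|x|}\le1$. Then $\int\zeta Z\,dx=\langle g-f,G\rangle$, where
\[
G(y',k')=\varphi(k-k')\,\zeta_1(X_\mu(y',k')),\qquad\zeta_1(x'):=\frac12\int\sgn(x-x')\zeta(x)\,dx .
\]
Here $|\zeta_1|\le C$ and $\zeta_1'=-\zeta$. By \eqref{Xlip},
\[
\int\zeta(X_\mu)^2|\nabla X_\mu|^2dy'\le C\int\zeta(X_\mu)^2\,\partial_{y}X_\mu\,dy'\le C .
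\]
Since $\varphi\in L^2$, the right hand side of \eqref{test} is at most $Crd$. By duality $\|Z\|_*\le Crd$, where $\|Z\|_*:=\sup_k\|Z(\cdot,k)\|_{L^2(e^{-\alpha|x|}dx)}$. The function $D$ is bounded, so Minkowski's inequality and \eqref{theta} give $\|D\|_*\le Crd/(1-\theta)$. At $y=Y_\rho(x,k)$ we have $|X_\mu-X_\rho|(y,k)\le|D(x,k)|$, by \eqref{Xlip}. Therefore
\begin{equation}\label{dX}
\int|X_\mu-X_\rho|^2f\le\int|D|^2\rho\le C(rd)^2 .
\end{equation}

\textbf{Step 3. The measure and the field.} For $\|\Lambda\|_{W^{1,\infty}}\le1$ write
\[
\langle\mu-\rho,\Lambda\rangle=\langle g-f,\Lambda(X_\mu,k)\rangle+\langle f,\Lambda(X_\mu,k)-\Lambda(X_\rho,k)\rangle .
\]
This is $O(rd)$ by \eqref{Xlip}, \eqref{test} and \eqref{dX}. In particular $\|F_\mu-F_\rho\|_\infty\le Crd$. The kernel $\sgn(x-x')\varphi'(k-k')(F_\rho(x)-F_\rho(x'))$ is bounded and Lipschitz, so $\|u_\mu-u_\rho\|_\infty\le Crd$ as well. Hence $|\bb_\mu-\bb_\rho|\le C|X_\mu-X_\rho|+Crd$. We conclude with \eqref{dX} and $f^2\le f$. \qed

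\medskip
The remaining assertions of theorem \ref{main} follow from the next statement, which concerns a single time.

\begin{prop}\label{equiv}
Let $R_N$ satisfy (A) and let $\rho$ be admissible. Then $\cE=0$ if and only if $\mu_N\to\rho$ weakly in probability. In that case $\rho_{N:1}\to\int\rho\,dk$ weakly.
\end{prop}
\begin{proof}
By lemma \ref{averaging} and \eqref{pairing}, $\cE=0$ means that $\EE\langle\cD\mu_N-f,G_m\rangle^2\to0$ for every $m$. The span of the $G_m$ is dense in $C_0(\R^2)$ and $f$ has mass one. So this is equivalent to $\cD\mu_N\to f$ weakly in probability. The latter follows from $\mu_N\to\rho$, because $\cD$ is continuous at $\rho$.

Conversely, suppose that $\cD\mu_N\to f$. Since $|Y_\mu-x|\le1/c$, the measures $\EE\mu_N$ and $\rho_{N:1}$ are tight. By lemma \ref{compact}, each limit law is carried by those $\mu\in\cA$ for which $\cD\mu=f$. By proposition \ref{coercive} the only such $\mu$ is $\rho$.
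\end{proof}

\section{Typicality of the Assumption $\cE(0)=0$}\label{s:typ}

We first realize every admissible profile, and then prove corollary \ref{quench}.

\textbf{Step 1. Arbitrary profiles.} Let $\rho$ be admissible, $f=\cD\rho$ and $L=\sqrt N$. To each lattice point $z=(2\pi m/L,n/L)$, with $m,n\in\mathbb Z$, attach the function $\mathsf e_z$ with Fourier transform
\[
L^{1/2}\,\one_{[n/L,(n+1)/L)}(k)\,e^{-2\pi imLk}.
\]
These functions are orthonormal, and $\langle\mathsf e_z,e^{i(\ep\xi x+ap)}\mathsf e_z\rangle=e^{i(\xi,a)\cdot z}+O((|\xi|+|a|)/L)$.

The lattice has $N/2\pi$ points per unit area and $f\le\frac1{2\pi}$. Hence we can select $N$ lattice points whose empirical measure converges to $f$, together with its second moment in $k$. To do so, tile a large square by squares $Q$ of side $s$ and take $\lfloor(1-s)N\int_Qf\rfloor$ points in each. Place the remaining points elsewhere in the strip $|k|\le1$, and use a diagonal argument.

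Let $\Psi_N$ be the Slater determinant of the selected $\mathsf e_z$, and let $\psi_N:=\cU_N\Psi_N$. In this state the mean of $A[G]$ tends to $\langle f,G\rangle$, and its variance is at most $\ep\|\Op(G)\|^2$. Therefore
\begin{equation}\label{trial}
\cE=0,\qquad\ep\langle\psi_N,H_N\psi_N\rangle\to\langle\rho,k^2/2\rangle .
\end{equation}

\textbf{Step 2. The ground state profile.} We recall the Lieb equation and the dressed energy; see \cite{LL} and chapter I of \cite{KBI}. For $K\ge0$ let $\mathsf T_Kq:=\frac1{2\pi}\varphi*(\one_{[-K,K]}q)$. On bounded functions this operator has norm $\frac2\pi\arctan\frac Kc<1$. Define even functions $q_K,\fe_K$ and a number $\nu(K)$ by
\[
q_K=1+\mathsf T_Kq_K,\qquad\fe_K=\tfrac12k^2-\nu(K)+\mathsf T_K\fe_K,\qquad\fe_K(\pm K)=0 .
\]
The last condition determines $\nu(K)$ because $1\le q_K\le C(1+K)$.

Differentiation in $k$ gives $\fe_K'=k+\mathsf T_K\fe_K'$. On odd functions, $\mathsf T_K$ has a nonnegative kernel on $(0,\infty)$. Hence $\fe_K'(k)\ge k$ for $k>0$, so $\fe_K<0$ for $|k|<K$ and $\fe_K>0$ for $|k|>K$. Differentiation in $K$ gives $\partial_K\fe_K=-\nu'q_K$, and therefore
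\[
\nu'(K)=\frac{\fe_K'(K)}{q_K(K)}\ge\frac K{C(1+K)} .
\]
Thus $\nu$ is an increasing bijection of $[0,\infty)$. Put
\begin{equation}\label{rhoU}
K(x):=\nu^{-1}\big((\nu_0-U(x))_+\big),\qquad\rho_U(x,k):=\frac1{2\pi}\,q_{K(x)}(k)\,\one_{|k|\le K(x)},
\end{equation}
where $\nu_0$ is chosen so that $\rho_U$ has mass one. This density is admissible.

Let $\fe(x,k):=\fe_{K(x)}(k)+(U(x)-\nu_0)_+$, with positive and negative parts $\fe_\pm\ge0$. Then $\frac12k^2+U-\nu_0=\fe+\frac1{2\pi}\varphi*\fe_-$. For $\mu\in\cA$ it follows that
\[
\mathcal F(\mu):=\big\langle\mu,\tfrac12k^2+U\big\rangle=\nu_0-\frac1{2\pi}\int\fe_-+\int\fe_+\mu+\frac1{2\pi}\int\fe_-\,(1+\varphi*\mu-2\pi\mu).
\]
The last two integrals are nonnegative, and both vanish exactly when $\mu=\rho_U$. So $\rho_U$ is the unique minimizer of $\mathcal F$ on $\cA$.

\textbf{Step 3. Upper bound on the ground state energy $E_N$.} Let $\psi_N$ be the states of step 1 for $\rho_U$. Take smooth $\chi,\tilde\chi$ with $\chi^2+\tilde\chi^2=1$, where $\chi$ has compact support and $\chi=1$ on $\{U\le\nu_0\}$. For $S\subset\{1,\dots,N\}$ put $\chi_S:=\prod_{j\in S}\chi(\ep x_j)\prod_{j\notin S}\tilde\chi(\ep x_j)$. Viewing $\psi_N$ as a symmetric function, the IMS formula gives
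\[
\sum_S\langle\chi_S\psi_N,H_N\chi_S\psi_N\rangle=\langle\psi_N,H_N\psi_N\rangle+O(\ep).
\]
Freeze the variables outside $S$ and discard the nonnegative terms of $H_N$ which involve them. What remains is an $|S|$-particle trial function. Complete it with $N-|S|$ particles in an interval of length $N$ adjacent to the support of $\chi(\ep\cdot)$, placed in the modulus of the free fermion Dirichlet ground state. This costs at most $C(N-|S|)$. By \eqref{trial} and proposition \ref{equiv},
\[
\ep E_N\le\ep\langle\psi_N,H_N\psi_N\rangle+\int(U\chi^2+C\tilde\chi^2)\rho_{N:1}+o(1)=\mathcal F(\rho_U)+o(1).
\]

\textbf{Step 4. Proof of corollary \ref{quench}.} By step 3 the ground states satisfy (A) and have tight densities. By lemma \ref{compact} and lower semicontinuity, each limit law $\Pi$ is carried by $\cA$ and satisfies $\int\mathcal F\,d\Pi\le\mathcal F(\rho_U)$. Step 2 gives $\Pi=\delta_{\rho_U}$, and theorem \ref{main} applies. \qed

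\section{The Bethe extension. Proof of the averaging lemma}\label{s:bethe}

We begin with a local exclusion bound in the manner of Dyson and Lenard \cite{DL}.

\begin{lem}\label{number}
Let $n_b(x)$ be the occupation numbers of a grid of mesh $L\ge1$. Then
\[
\ep^2\int\sum_bn_b^2\,|\psi|^2\le C\ep L\,\en{\psi}^2 .
\]
\end{lem}
\begin{proof}
By the Cauchy--Schwarz inequality it suffices to treat $L=1$. By Neumann bracketing, it suffices to show that $m\ge4$ particles in a unit interval have Neumann energy at least $m^2/C$. Let $e_0>0$ be the Neumann ground state energy of two particles in that interval. Split the interval into $r=\lfloor\sqrt m/2\rfloor$ equal cells. The energy of $s>r$ particles in one cell is
\[
\frac1{s-1}\sum_{i<j}\Big(\tfrac12p_i^2+\tfrac12p_j^2+(s-1)c\,\delta(x_i-x_j)\Big)\ge\frac s2\,r^2e_0,
\]
by scaling. The cells with at most $r$ particles contain at most $r^2\le m/4$ particles in total. So the energy is at least $\frac38mr^2e_0$.
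\end{proof}

In particular $\delta_\beta:=\ep^2\sum_bn_b^2$, which is at least $\ep$, satisfies
\begin{equation}\label{delta}
\|\delta_\beta^{1/2}\cJ\psi\|^2\le C\ep\ell\,\en{\psi}^2 .
\end{equation}

The \emph{Bethe extension} of $\psi\in L^2(\W_n)$ is $\Ext\psi:=\sqrt{n!}\,e^{i\Theta(p)}\cU_n^*\psi$. By theorem \ref{plancherel},
\begin{equation}\label{norm}
\Ext\psi=\psi\ \text{ on }\W_n,\qquad\|\Ext\psi\|_{L^2(\R^n)}^2=n!\,\|\psi\|^2 .
\end{equation}
Let $\cB_n$ be the range of $\Ext$, and let $s_i$ exchange the variables $i$ and $i+1$. A function $u\in L^2(\R^n)$ lies in $\cB_n$ exactly when $e^{-i\Theta}\hat u$ is antisymmetric. Equivalently, $(c-i(k_{i+1}-k_i))\hat u$ is odd under $s_i$ for each $i$. In the variable $r=(x_{i+1}-x_i)/2$, with $x_i+x_{i+1}$ and the other variables fixed, this says that $(\partial_r-c)u$ is odd, or
\begin{equation}\label{reflect}
u(r)-u(-r)=c\int_{-r}^ru(r')\,dr' .
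\end{equation}
These are the integral reflection relations of \cite{Gu}. They show that if all variables of $u\in\cB_n$ except $m$ consecutive ones are frozen, the result lies in $\cB_m$ for almost every value of the frozen variables. Also, $\cB_n$ is invariant under $x\mapsto(-x_n,\dots,-x_1)$.

\begin{lem}\label{local}
Let $\mathcal C\subset\R^n$ be open, convex and permutation invariant. If $u\in\cB_n$ vanishes on $\mathcal C\cap\W_n$, then it vanishes on $\mathcal C$.
\end{lem}
\begin{proof}
Put $\|u\|_\lambda:=\|e^{-\lambda|x|^2}u\|_{L^2(\mathcal C)}$. This norm is permutation invariant. For $x\in\mathcal C$, the segment of integration in \eqref{reflect} lies in $\mathcal C$. After conjugation by the weight, the integral operator there has a kernel bounded by
\[
c\,e^{-2\lambda(r^2-r'^2)}\one_{|r'|<|r|}\le c\,e^{-2\lambda(|r|-|r'|)^2}.
\]
Schur's test gives $\|u-u\circ s_i\|_\lambda\le C\lambda^{-1/2}\|u\|_\lambda$. The same then holds for every permutation, with a constant $C_n$. On each of the $n!$ chambers of $\mathcal C$, some permutation of $u$ vanishes. So $\|u\|_\lambda\le C_n\lambda^{-1/2}\|u\|_\lambda$, and we take $\lambda$ large.
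\end{proof}

The factor $n!$ in \eqref{norm} can be avoided if only a few particles are displaced, in suitable directions. A \emph{move of order $n$} consists of a label $j$, a set $L$ of $n$ other labels, and a vector $z\in\R^N$ supported on $\{j\}\cup L$, such that
\[
\sgn z_l=\sigma_l:=\sgn(l-j)\qquad(l\in L).
\]
We write $\int_{(n)}$ for summation over $j,L$ and integration over $z$, and $|z|$ for the $\ell^1$ norm.

\begin{lem}\label{moves}
Let $\lambda>0$.

1. For $\psi\in L^2(\W_N)$,
\[
\int_{\W_N}\int_{(n)}e^{-\lambda|z|}\,|\Ext\psi(x+z)|^2\,dx\le(2N/\lambda)^{n+1}\|\psi\|^2 .
\]

2. If $I$ is a bounded interval and $\psi\in L^2(\W_m)$ is supported in $I^m$, then
\[
\sum_j\int_{\W_m\cap I^m}\int_{x_j+a\notin I}e^{-\lambda|a|}|\Ext\psi(x+ae_j)|^2\,da\,dx\le\frac4\lambda\int|\psi|^2\sum_ie^{-\frac\lambda2\dist(x_i,\partial I)} .
\]
\end{lem}
\begin{proof}
Let $u\in\cB_r$, let $J$ be an interval, and let $u'$ be the Bethe extension of $\one_{J^r}u|_{\W_r}$. By lemma \ref{local}, $u'=u$ on $J^r$. Using \eqref{norm} in the last $r-1$ variables, and then in all $r$ variables,
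\[
\int_{J\times(\W_{r-1}\cap J^{r-1})}|u|^2\le\frac{\|u'\|^2}{(r-1)!}=r\int_{\W_r\cap J^r}|u|^2 .
\]
We deduce that for $u\in\cB_m$ and $s\in\R$
\begin{equation}\label{oneshift}
\int_0^\infty e^{-\lambda a}\int_{s<x_2<\dots<x_m}|u(s+a,x_2,\dots,x_m)|^2\le\int_{s<x_1<\dots<x_m}|u|^2\sum_{i=1}^me^{-\lambda(x_i-s)} .
\end{equation}
Indeed, first replace the weight $e^{-\lambda a}$ by $\one_{a<\varrho}$ on both sides, and put $J=(s,s+\varrho)$. Split the left hand side according to the number $r-1$ of the points $x_2,\dots,x_m$ which lie in $J$. Then apply the previous inequality in the first $r$ variables. Integration against $\lambda e^{-\lambda\varrho}d\varrho$ gives \eqref{oneshift}. Its mirror image holds as well.

For part 1, suppose that $l=\max L>j$. Freeze $x_1,\dots,x_{l-1}$, the point $s=x_l$ and the vector $z'=z-z_le_l$. Apply \eqref{oneshift} in the variables $l,\dots,N$, and then integrate over $s>x_{l-1}$ and over $x_1,\dots,x_{l-1}$. This gives
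\[
\int_{\W_N}\int_0^\infty e^{-\lambda z_l}|\Ext\psi(x+z)|^2dz_l\,dx\le\int_{\W_N}|\Ext\psi(x+z')|^2\int_{x_{l-1}}^{x_l}\sum_{i\ge l}e^{-\lambda(x_i-s)}ds\,dx .
\]
The sum over $l$ of the inner integrals is at most $\sum_i\int_{-\infty}^{x_i}e^{-\lambda(x_i-s)}ds=N/\lambda$. So removing the outermost label on the right costs a factor $N/\lambda$. The same holds on the left. The label $j$ is removed last, at the cost $2N/\lambda$, since $z_j$ takes both signs. The number of labels of $L$ to the right of $j$ can take $n+1\le2^n$ values, which proves part 1.

For part 2, let $x_*$ be the right endpoint of $I$. If $s=x_j$ and $s+a>x_*$, then $e^{-\lambda a}\le e^{-\lambda a/2}e^{-\lambda(x_*-s)/2}$. Repeat the argument with $\lambda/2$ in place of $\lambda$, and use $x_*-s\ge x_*-x_i\ge0$. The left endpoint is treated symmetrically.
\end{proof}

We call a bounded function $\fm(\omega,\beta,k)$ a \emph{symbol} if it is symmetric in the $k_j$ within each block. For fixed $\omega,\beta$ it acts on $L^2(\W_\beta)$ as $\widehat\fm:=\cU_\beta\,\fm(p)\,\cU_\beta^*$. All symbols below have the following property:
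\begin{equation}\label{osc}
\text{setting the $k_j$ of block $b$ equal to $0$ changes $\fm$ by at most $C\ep n_b$.}
\end{equation}
The modified symbol acts trivially on the tensor factor $L^2(\W_{n_b})$.

The observables $A[G]$ involve displacements in both directions. We therefore start from a modification which involves only moves. Let $\xi$ range over a bounded set, put $\eta:=\ep\xi$, and let
\[
\kappa(q):=\frac1{2\ep}\log\frac{c^2+q^2}{c^2+(q-\eta)^2}=\xi\int_0^1\frac{q-s\eta}{c^2+(q-s\eta)^2}\,ds .
\]
Then $\kappa(q)=\int\check\kappa(a)e^{iaq}da$ with $|\check\kappa(a)|\le Ce^{-c|a|}$. For $g(k)=\int\gamma(a)e^{iak}da$, with $\gamma$ bounded and supported in $[-\varrho,\varrho]$, define
\[
B(\xi,g):=\cU_N\Big(\ep\sum_je^{i\eta x_j}g(p_j)\exp\Big(\ep\sum_{l\ne j}\kappa(p_l-p_j)\Big)\Big)\cU_N^* .
\]
This operator is bounded by $C\|g\|_\infty$, both for $\|\cdot\|$ and for $\en{\cdot}$.

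\begin{lem}\label{Blemma}
With $Y_j:=Y_{\mu_N}(X_j,k_j)$, and uniformly for bounded $\xi$, $\varrho$ and $\|\gamma\|_\infty$,
\[
B(\xi,g)\sim\ep\sum_je^{i\xi Y_j}g(k_j)\exp\Big(\ep\sum_{l\neq j}\kappa(k_l-k_j)\Big).
\]
\end{lem}

\emph{Proof.} \textbf{Step 1. Expansion into moves.} Write $B=B(\xi,g)$. We have $e^{i\Theta(p)}e^{i\eta x_j}=e^{i\eta x_j}e^{i\Theta(p+\eta e_j)}$ and $e^{i\arctan(q/c)}=|c+iq|/(c-iq)$. The factor involving $\kappa$ cancels the moduli, and leaves
\[
\Ext B\psi=\ep\sum_je^{i\eta x_j}g(p_j)\prod_{l\ne j}\big(1+\ep\lambda_{\sigma_l}(p_l-p_j)\big)\Ext\psi ,
\]
where, for $\sigma=\pm1$,
\[
\lambda_\sigma(q):=\frac{-i\sigma\xi}{c+i\sigma\eta-i\sigma q}=-i\sigma\xi\int_0^\infty e^{-(c+i\sigma\eta)s}e^{i\sigma sq}\,ds .
\]
Expanding the product, we find for $x\in\W_N$
\begin{equation}\label{series}
B\psi(x)=\sum_{n\ge0}\ep^{n+1}\int_{(n)}e^{i\eta x_j}K(z)\,\Ext\psi(x+z),
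\end{equation}
with the kernel
\[
K(z):=\gamma\Big(\sum_iz_i\Big)\prod_{l\in L}\big(-i\sigma_l\xi\,e^{-(c+i\sigma_l\eta)|z_l|}\big).
\]
On the support of $K$ we have $|z|\le\varrho+2\sum_{l\in L}|z_l|$. Hence
\begin{equation}\label{Kbound}
|K(z)|\le\|\gamma\|_\infty|\xi|^ne^{c\varrho/2}e^{-c|z|/2}.
\end{equation}

\textbf{Step 2. The same expansion for boxes.} Consider the symbol
\[
\fm:=\ep\sum_je^{i\xi X_j}g(k_j)\prod_{b\ne b_j}\Big(1+\ep\sum_{l:\,b_l=b}\lambda_{\sigma_l}(k_l-k_j)\Big),
\]
which satisfies \eqref{osc}. We have $\lambda_\sigma=-\frac i2\sigma\xi\varphi+\kappa+O(\ep)$, and $\sigma_l=\sgn(X_l-X_j)$ when $b_l\ne b_j$. Replacing each factor $1+s$ by $e^s$, and restoring the block of $j$, we see that $\fm$ differs by $O(\delta_\beta)$ from the symbol in the statement. By \eqref{delta} it suffices to prove $B\sim\fm$.

Call a move \emph{separated} if its labels lie in pairwise distinct blocks. Let $\Ext_\beta$ be the tensor product of the Bethe extensions of the blocks. Expanding as before, for $x\in\W_\beta$,
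\begin{equation}\label{series2}
\widehat\fm\psi_\beta(x)=\sum_{n\ge0}\ep^{n+1}\int_{(n)}\one_{\rm separated}\;e^{i\xi X_j}K(z)\,\Ext_\beta\psi_\beta(x+z).
\end{equation}

\textbf{Step 3. Comparison on $\Omega_\beta$.} We first restrict to those $\beta$ with $\delta_\beta\le\sqrt{\ep\ell}$. Say that a move \emph{exits} if $x_i+z_i\notin I_{b_i}$ for some $i$. Lemma \ref{local}, applied to one block after another, shows that $\Ext\psi=\Ext_\beta\psi_\beta$ on $\prod_iI_{b_i}$. So the two extensions agree on moves which do not exit.

We use the following bound in $L^2(dx\,d\omega/\ell)$. Suppose that for each $(x,\omega)$ a function $Z$ of moves of order $n$ vanishes except on at most $\vartheta N^{n+1}/n!$ pairs $(j,L)$. Suppose also that
\[
\iint\int_{(n)}e^{-c|z|/2}|Z|^2\,dx\,\frac{d\omega}\ell\le\vartheta'(CN)^{n+1}\|\psi\|^2 .
\]
Then \eqref{Kbound} and the Cauchy--Schwarz inequality give
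\begin{equation}\label{CS}
\Big\|\ep^{n+1}\int_{(n)}KZ\Big\|\le C^{n+1}\Big(\frac{\vartheta\vartheta'}{n!}\Big)^{1/2}\|\psi\| .
\end{equation}
The value $\vartheta=1$ is always allowed. By part 1 of lemma \ref{moves}, so is $\vartheta'=1$ whenever $|Z|\le|\Ext\psi(x+z)|$. On $\Omega_\beta$, the difference between \eqref{series} and \eqref{series2} has four parts.

(i) Replacing $e^{i\eta x_j}$ by $e^{i\xi X_j}$ in \eqref{series}. Here $\vartheta'=(\ep\ell)^2$.

(ii) The moves in \eqref{series} which are not separated. At most $\delta_\beta N^2$ ordered pairs of labels share a block, so $\vartheta=(n+1)^2\sqrt{\ep\ell}$.

(iii) The separated exiting moves in \eqref{series}. The function $\Ext\psi$ does not depend on $\omega$, and the proportion of $\omega$ for which a given move exits is at most $|z|/\ell\le Ce^{c|z|/4}/\ell$. Part 1 of lemma \ref{moves} with $\lambda=c/4$ gives $\vartheta'=1/\ell$.

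(iv) The exiting moves in \eqref{series2}. Each block contains at most one displaced particle. Use part 2 of lemma \ref{moves} in a block where an exit occurs, and part 1 with $n=0$ in the other $n$ displaced blocks. These are inequalities between nonnegative operators on different tensor factors, so they can be multiplied. After summation over the blocks we obtain the bound
\[
C^{n+1}N^n\int|\psi_\beta|^2\sum_ie^{-\frac c4\dist(x_i,\,\omega+\ell\mathbb Z)} .
\]
Summing over $\beta$ and averaging over $\omega$ gives $\vartheta'=1/\ell$.

In each case the sum of \eqref{CS} over $n$ is $o(1)\|\psi\|$.

\textbf{Step 4. The remaining terms.} Let $\chi_b$ be the indicator function of the event that all particles of block $b$ lie in $I_b$. Then $(1-\chi_b)\psi_\beta=0$, and $\chi_b$ commutes with the modified symbol in \eqref{osc}. Thus
\[
\|\one_{\W_\beta\setminus\Omega_\beta}\widehat\fm\psi_\beta\|^2\le\sum_b\|(1-\chi_b)\widehat\fm\psi_\beta\|^2\le C\delta_\beta\|\psi_\beta\|^2 .
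\]
Finally, apply \eqref{delta} to $\psi$ and to $B\psi$. The sectors with $\delta_\beta>\sqrt{\ep\ell}$ contribute at most $C\sqrt{\ep\ell}\,\en{\psi}^2$ to $\|\cJ B\psi-\fm\cJ\psi\|^2$. \qed

\medskip
\emph{Proof of lemma \ref{averaging}.} \textbf{Step 1. Part 1.} Put $Q_a:=\cU_N(\ep\sum_le^{iap_l})\cU_N^*$. This is a contraction for both norms, and $Q_a\psi=\ep\sum_l\Ext\psi(\cdot+ae_l)$ on $\W_N$; compare the local densities of \cite{DH}. We claim that
\begin{equation}\label{Qa}
Q_a\sim\langle\mu_N,e^{iak}\rangle .
\end{equation}
Let $s(k):=\sin(\varrho k)/(\varrho k)$, so that $0\le1-s\le\varrho|k|$. Lemma \ref{Blemma} with $\xi=0$ applies to $g=s$ and to $g=e^{iak}s$. If $\en{\psi}\le1$, then $\|(Q_a-B(0,e^{iak}s))\psi\|\le C\varrho$. The two corresponding symbols differ by at most $\langle\mu_N,1-s\rangle$, and
\[
\|\langle\mu_N,1-s\rangle\cJ\psi\|\le\|(1-B(0,s))\psi\|+o(1)\le C\varrho+o(1).
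\]
Letting $N\to\infty$ and then $\varrho\to0$ proves \eqref{Qa}.

Now remove the factor involving $\kappa$ by expanding its inverse in a power series. With
\[
g_\xi(k):=\int\check G(\xi,a)e^{i\eta a/2}e^{iak}da
\]
we get
\begin{equation}\label{AfromB}
A[G]=\int d\xi\,e^{\ep\kappa(0)}\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{\R^n}B\big(\xi,g_\xi e^{-i(a_1+\dots+a_n)k}\big)\,Q_{a_1}\cdots Q_{a_n}\prod_{i=1}^n\check\kappa(a_i)\,da_i .
\end{equation}
This converges absolutely in norm, uniformly in $N$. The same series for the symbols sums to $\int\ep\sum_je^{i\xi Y_j}g_\xi(k_j)\,d\xi=\langle\cD\mu_N,G\rangle+O(\ep)$. Part 1 follows from lemma \ref{Blemma}, \eqref{Qa} and dominated convergence.

\textbf{Step 2. Reduction of part 2 to convex potentials.} Theorem \ref{plancherel} gives $\frac i\ep[H_N,A[G]]=A[k\partial_yG]$, which is covered by part 1. Splitting $\partial_x^2V$ and $w''$ into their positive and negative parts, we can write $\ep^{-1}\mathscr V_N(t)$ as a difference of two functions of the form
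\[
\Phi(x)=\ep^{-1}\sum_jU(\ep x_j)+\sum_{i<j}W(\ep x_i-\ep x_j).
\]
Here $U,W$ are convex with bounded first and second derivatives, and $W$ is even. The function $\Phi$ is convex and symmetric. The assertion is linear in the potentials, so we may treat one such $\Phi$ and assume $|\Phi(x+z)-\Phi(x)|\le|z|$.

\textbf{Step 3. Bounds on commutators.} For an operator $S$ and $r\ge0$ put
\[
\mathfrak t_S(r):=\sup_{s\in\R}\|\one_{\Phi<s-r}\,S\,\one_{\Phi\ge s}\| .
\]
If $\psi$ is supported in $\{\Phi\ge s\}$, then $\Ext\psi$ vanishes on the convex set $\{\Phi<s\}$, by lemma \ref{local}. Thus $\Ext\psi(x+z)=0$ when $\Phi(x)<s-r$ and $|z|\le r$. It follows that $\mathfrak t_{Q_a}(|a|)=0$, and that only the moves with $|z|>r$ in \eqref{series} contribute to $\mathfrak t_B(r)$. For these moves $e^{-c|z|/2}\le e^{-cr/4}e^{-c|z|/4}$. Arguing as for \eqref{CS}, with $\lambda=c/4$ in lemma \ref{moves}, we get
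\[
\mathfrak t_{B(\xi,g)}(r)\le C\|\gamma\|_\infty\,e^{c\varrho/2}e^{-cr/4},
\]
where $C$ does not depend on $\varrho$.

Put $\bar a=\sum_i|a_i|$. In \eqref{AfromB} we have $\varrho\le C+\bar a$, so the operator $S=BQ_{a_1}\cdots Q_{a_n}$ there satisfies
\[
\mathfrak t_S(r)\le Ce^{c\bar a/2}e^{-c(r-\bar a)/4}.
\]
For $r<\bar a$ this follows from $\|S\|\le C$. Since $e^{3c|a|/4}\check\kappa(a)$ is integrable, we conclude that $\mathfrak t_A(r)\le Ce^{-cr/4}$ for $A=A[G]$.

Let $\pi_m:=\one_{m\le\Phi<m+1}$. Because $A$ is self-adjoint, this one-sided bound implies $\|\pi_mA\pi_{m'}\|\le Ce^{-c|m-m'|/4}$ for all integers $m,m'$. So $A=\sum_{n\in\mathbb Z}A_n$, where $A_n:=\sum_m\pi_{m+n}A\pi_m$ has norm at most $Ce^{-c|n|/4}$. We have $[\lfloor\Phi\rfloor,A_n]=nA_n$ and $0\le\Phi-\lfloor\Phi\rfloor\le1$. Therefore
\[
\tau\longmapsto A^\tau:=e^{i\tau\Phi}Ae^{-i\tau\Phi}
\]
is twice differentiable in operator norm, with derivatives bounded uniformly in $N$. In particular $\dot A[G]$ is uniformly bounded, and
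\begin{equation}\label{quotient}
\big\|i[\Phi,A]-\tau^{-1}(A^\tau-A)\big\|\le C\tau\qquad(0<\tau\le1).
\end{equation}

\textbf{Step 4. The symbol of $A^\tau$.} Let $F_j:=-U'(X_j)-\ep\sum_iW'(X_j-X_i)$, which is constant on each block. Put
\[
\mu_N^\tau:=\ep\sum_j\delta_{(X_j,\,k_j+\tau F_j)},\qquad\fm^\tau:=\langle\cD\mu_N^\tau,G\rangle .
\]
The symbol $\fm^\tau$ satisfies \eqref{osc}. We claim that $A^\tau\sim\fm^\tau$ for fixed $\tau$.

On $\Omega_\beta$, Taylor's formula gives $\Phi=\mathrm{const}-\sum_jF_jx_j+\sum_{b\le b'}r_{bb'}$. Here $r_{bb'}$ depends only on the particles of the blocks $b,b'$, and
\[
|r_{bb'}|\le C\ep^2\ell^2n_bn_{b'}+C\ep\ell^2n_b\one_{b=b'} .
\]
Extend $r_{bb'}$ by zero when one of those particles is outside its box. Up to a constant phase, $e^{-i\tau\Phi}$ acts on each $\psi_\beta$ as the unitary $J=e^{i\tau\sum_jF_jx_j}\prod_{b\le b'}e^{-i\tau r_{bb'}}$ of $L^2(\W_\beta)$. It is also uniformly bounded for $\en{\cdot}$. By part 1, $(A^\tau\psi)_\beta$ may therefore be replaced by $J^*\widehat{\fm^0}J\psi_\beta$, with a total error $o(1)\en{\psi}$.

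The first factor of $J$ is a Galilean boost of each block. Since $\Theta$ depends only on differences of rapidities, this factor conjugates $\widehat{\fm^0}$ into $\widehat{\fm^\tau}$. By \eqref{osc},
\[
\big\|[e^{-i\tau r_{bb'}},\widehat{\fm^\tau}]\big\|\le C\ep(n_b+n_{b'})\|r_{bb'}\|_\infty .
\]
Summing over $b\le b'$ gives $\|J^*\widehat{\fm^0}J-\widehat{\fm^\tau}\|\le C\min(1,\ell^2\delta_\beta)$. The claim follows from \eqref{delta}, because $\ep\ell^3\to0$.

\textbf{Step 5. Conclusion.} The function $\tau\mapsto\fm^\tau$ has a uniformly bounded second derivative. Its first derivative at $0$ is $\int(u_{\mu_N},F_{\mu_N})\cdot\nabla G(Y_{\mu_N},k)\,d\mu_N$, computed with the potentials $U,W$. Combine step 4 with \eqref{quotient}, let $N\to\infty$, and then let $\tau\to0$. \qed

\medskip
\emph{Proof of lemma \ref{compact}.} By \eqref{Qa} and theorem \ref{plancherel}, for each $a$,
\[
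\EE\langle\mu_N,1-\cos ak\rangle\le a^2\ep\,\tr(H_NR_N)+o(1).
\]
Averaging over small $a$ shows that $\EE\mu_N$ is tight in $k$. It is tight in $x$ by assumption, so the laws are tight. Passing to the limit in $N$, dividing by $a^2$ and letting $a\to0$ gives the moment bound.

By lemma \ref{number}, $\int\mu\otimes\mu(|x-x'|<s)\,d\Pi\le Cs$ for all $s>0$. So the convolutions of the $x$-marginal of $\mu$ with $s^{-1}\one_{[0,s]}$ are bounded in $L^2(d\Pi\,dx)$. By Fatou's lemma, this marginal lies in $L^2(\R)$ almost surely.

Let $G\in\mathcal S_0$. The Weyl relations give $\Op(G^2)=\Op(G)^2+O(\ep)$ in norm. On antisymmetric functions,
\[
0\le\sum_j\Op(G)_j^2\le\tr\Op(G)^2=\frac1{2\pi\ep}\int G^2 .
\]
Thus $\|A[G^2]\|\le\frac1{2\pi}\int G^2+O(\ep)$. The operator $A[G^2]$ is uniformly bounded for $\en{\cdot}$, so $A[G^2]^n\sim\langle\cD\mu_N,G^2\rangle^n$ for every $n$. Letting $N\to\infty$ and then $n\to\infty$, we get $\langle\cD\mu,G^2\rangle\le\frac1{2\pi}\int G^2$ almost surely. Taking $G$ in a countable dense set gives $\cD\mu\le\frac1{2\pi}$. Finally, $Y_\mu$ is increasing and absolutely continuous in $x$, so $\mu$ has the density $\cD\mu(Y_\mu,k)\,\partial_xY_\mu$. Hence $\mu\in\cA$. \qed

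\section{Appendix A}

We prove proposition \ref{target}. For admissible $\rho$ the function $\varphi*\rho$ is bounded, so $v\mapsto\varphi*(v\rho)/(1+\varphi*\rho)$ is a strict contraction of $L^\infty$. It also maps functions of linear growth in $k$ to bounded functions. Hence \eqref{veff} has a unique solution with $|v_\rho|\le C(1+|k|)$.

Below we drop the subscript $\rho$. Differentiating the definition of $u$ gives $\partial_xu=\partial_xF\,\partial_kY$. Also $\partial_yX=1/\partial_xY$ and $\partial_kX=-\partial_kY/\partial_xY$. Therefore
\[
\operatorname{div}\bb=\partial_xu\,\partial_yX+\partial_xF\,\partial_kX=0 .
\]

\begin{lem}\label{inverse}
Each probability density $f\le\min(\frac1{2\pi},C_1e^{-\alpha(|y|+|k|)})$ equals $\cD\rho$ for a unique admissible $\rho$. The constants of $\rho$ depend only on $c,C_1,\alpha$.
\end{lem}
\begin{proof}
We follow \cite{HD}. For fixed $x$, the right hand side of \eqref{fixed}, with $f$ in place of $g$, is an order preserving map of $Y(x,\cdot)\in C_b(\R)$. It is a contraction, as in \eqref{theta}. Iterating from $Y=x$ shows that its fixed point satisfies
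\[
s\le Y(x+s,k)-Y(x,k)\le s/(1-\theta)\qquad(s>0).
\]
Put $\rho:=f(Y,k)\,\partial_xY$. Then $f$ is the image of $\rho$ under $(Y,k)$, and \eqref{fixed} says that $Y=Y_\rho$. Uniqueness follows from proposition \ref{coercive}.
\end{proof}

\begin{lem}\label{change}
A weakly continuous curve $\rho$ of uniformly admissible densities solves \eqref{GHD} if and only if $f=\cD\rho$ solves \eqref{transport}.
\end{lem}
\begin{proof}
For $|v|\le C(1+|k|)$, consider the equation
\begin{equation}\label{cont}
\partial_t\rho+\partial_x(v\rho)+F\partial_k\rho=0 .
\end{equation}
By the definitions of $Y$ and $u$, it implies
\begin{equation}\label{Yt}
\partial_tY+F\partial_kY=u-\varphi*(v\rho).
\end{equation}
If $Y$ is Lipschitz in $t$, then $(t,x,k)\mapsto(t,Y,k)$ is bi-Lipschitz. Composing test functions with this map, we see that \eqref{cont} is then equivalent to
\[
\partial_tf+\partial_y(\tilde vf)+\partial_k(F(X)f)=0,\qquad\tilde v(Y,k):=\partial_tY+v\,\partial_xY+F\partial_kY .
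\]
Given \eqref{Yt}, the identity $\tilde v=k+u$ is exactly \eqref{veff}.

If $\rho$ solves \eqref{GHD}, then $Y$ is Lipschitz in $t$ by \eqref{Yt}, and \eqref{transport} follows. Conversely, let $f$ solve \eqref{transport}. Then $f$ is carried by the flow of $\bb$, whose speed is at most $C(1+|k|)$. Between the times $s$ and $t$, the mass which crosses the Lipschitz curve $y=Y(s,x,k)$ is $O(|t-s|)$, by the decay of $f$. So the right hand side of \eqref{fixed}, evaluated at $Y(s,x,\cdot)$, changes by $O(|t-s|)$ when $f(s)$ is replaced by $f(t)$. By the contraction property, $Y$ is Lipschitz in $t$. Define $v$ by $\tilde v=k+u$. Then \eqref{cont} and \eqref{Yt} hold, so $v=v_\rho$.
\end{proof}

\emph{Proof of proposition \ref{target}.} Let $\mathcal K$ be the set of curves of probability densities on $[0,T]$ with
\[
f(t)\le\min\Big(\frac1{2\pi},\,C_1e^{-\alpha_1(|y|+|k|)}\Big),\qquad\|f(t)-f(s)\|_{H^{-1}}\le C_2|t-s| .
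\]
It is convex and compact in $C([0,T];H^{-1})$. For $f\in\mathcal K$, let $\rho$ be given by lemma \ref{inverse}, and let $\Gamma f$ be the image of $\cD\rho^{in}$ under the flow of $\bb_\rho$. This flow preserves area, and $|\bb_\rho-(k,0)|\le C$ independently of $\rho$. Hence $\alpha_1$, $C_1$ and then $C_2$ can be chosen so that $\Gamma\mathcal K\subset\mathcal K$.

If $f_n\to f$ in $\mathcal K$, then $\rho_n(t)\to\rho(t)$ weakly, by proposition \ref{coercive}. The uniformly Lipschitz fields $\bb_{\rho_n}$ then converge pointwise, and so do their flows. Thus $\Gamma$ is continuous. Schauder's theorem provides a fixed point, which yields a solution of \eqref{GHD} by lemma \ref{change}.

The proof of theorem \ref{main} applies to any solution and does not use uniqueness. Two solutions with the same datum are therefore both limits of $\mu_N(t)$, for the initial states of step 1 in section \ref{s:typ}. Hence they coincide. \qed

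\end{document}
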